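\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PM}{\mathsf{pm}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\SV}{\mathscr{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CPM}{\textsc{\#Perfect Matching}}
\title{The Parity of a Vortex:\\ Counting Perfect Matchings Beyond Minor-Closed Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent Thilikos and Wiederrecht classified the minor-closed classes in which perfect matchings can be counted in polynomial time. We remove the hypothesis of minor-closure. We identify a bipartite subcubic parametric graph $\B_t$ and give, for each $t$, a polynomial-time algorithm for the weighted number of perfect matchings of every graph that contains no subdivision of $\B_t$ with all paths of odd length. These graphs may have arbitrarily large clique minors, and they need not be bipartite.

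This yields a complexity dichotomy for all classes that are closed under subgraphs and under shortening a subdivided edge by two. Counting is polynomial if the class misses some $\B_t$, and it is $\#\mathsf P$-complete otherwise. Classes closed under minors, topological minors, immersions or odd minors are special cases. The algorithm rests on a structure theorem: wherever such a graph has a large shallow vortex, fixing boundedly many matching edges leaves no large wall among the edges that can still be used.
\end{abstract}

\section{Introduction}

We study which restrictions on a graph make \CPM\ tractable. The broadest complete answer so far \cite{TW} concerns minor-closed classes. Minors, however, fit the problem poorly. Subdividing an edge twice preserves the number of perfect matchings, while subdividing every edge once makes the problem trivial. The minor relation does not distinguish these two operations. In this paper we find the boundary of tractability for a containment relation that does.

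\subsection{Some history}

Kasteleyn \cite{Kas} counted the perfect matchings of a planar graph with one Pfaffian. Valiant \cite{Val} proved that the problem is $\#\mathsf P$-complete for bipartite graphs. The planar algorithm was extended to surfaces \cite{GL,Tes} and to graphs excluding a single-crossing minor \cite{Cur,EV}. Curticapean and Xia \cite{CX} then proved hardness for $K_8$-minor-free graphs.

Thilikos and Wiederrecht \cite{TW} closed the gap. Their \emph{shallow vortex grid} $\SV_k$ is a $(k\times4k)$-cylindrical grid with $k$ consecutive pairs of crossing edges on one boundary cycle. Let $\mathcal S$ be the class of all minors of these grids. They proved that a minor-closed class is tractable if it does not include $\mathcal S$, and hard otherwise.

Beyond minor-closed classes, the known structural algorithms mainly concern bipartite graphs. They cover Pfaffian bipartite graphs \cite{RST} and bipartite graphs excluding a single-crossing matching minor \cite{GTW}. The latter paper also proves hardness for a bipartite version of the shallow vortex.

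\subsection{Our main result}

A \emph{bisubdivision} of a graph $F$ is obtained by replacing each edge by a path of odd length. We write $F\le G$ if some subgraph of $G$ is a bisubdivision of $F$. A class is \emph{closed} if it contains $F$ whenever it contains some $G\ge F$.

The \emph{elementary $r$-wall} has vertices $(i,j)\in[r]\times[2r]$, the edges $(i,j)(i,j+1)$, and the edges $(i,j)(i+1,j)$ with $i+j$ even. Its vertices of degree one are deleted. Its \emph{top pegs} are $(1,2),(1,4),\dots,(1,2r-2)$.

\begin{definition}
Let $x_1,\dots,x_{4t}$ be the top pegs of the elementary $(4t+1)$-wall. The graph $\B_t$ is obtained by adding, for each $i\in[t]$, a path of length two from $x_{4i-3}$ to $x_{4i-1}$ and another from $x_{4i-2}$ to $x_{4i}$.
\end{definition}

The graph $\B_t$ is bipartite, subcubic and $2$-connected. For a graph with edge weights $w$, let $\PM(G)=\sum_M\prod_{e\in M}w(e)$, where $M$ ranges over the perfect matchings.

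\begin{theorem}\label{algo}
For every $t$ there is a polynomial-time algorithm that computes $\PM(G)$ for every integer-weighted graph $G$ with $\B_t\not\le G$.
\end{theorem}

By interpolation, the algorithm also computes the generating function of \cite{TW}. Hence it solves \textsc{Exact Perfect Matching} on these graphs.

\begin{theorem}\label{main}
Let $\mathcal G$ be a closed class. If $\B_t\notin\mathcal G$ for some $t$, then \CPM\ is polynomial-time solvable on $\mathcal G$. Otherwise it is $\#\mathsf P$-complete on $\mathcal G$.
\end{theorem}

Every class closed under minors, topological minors, immersions or odd minors is closed in our sense. For minor-closed classes Theorem~\ref{main} is the dichotomy of \cite{TW}. In general it goes further: for $t\geq 2$, the class $\{G:\B_t\not\le G\}$ contains the $1$-subdivision of every graph, so it excludes no minor and no topological minor. In terms of forbidden graphs, the criterion is as follows.

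\begin{corollary}\label{cor}
Let $\mathcal F$ be any set of graphs. On the graphs that contain no bisubdivision of a member of $\mathcal F$, \CPM\ is polynomial-time solvable if $\mathcal F$ has a bipartite subcubic member in $\mathcal S$. Otherwise it is $\#\mathsf P$-complete.
\end{corollary}

Theorem~\ref{algo} needs no closure assumption. So every subgraph-closed class is tractable unless it contains a bisubdivision of every $\B_t$. Shortening paths is needed only to exclude padding. For instance, subdivide each edge of $\B_t$ exactly $2^{|V(\B_t)|}$ times. The subgraphs of the resulting graphs are either forests or so large that counting takes polynomial time.

We do not require bisubdivisions to be conformal. The question on matching minors raised in \cite{TW} is therefore a different one, and it is not answered here.

\subsection{Our approach}

A graph with $\B_t\not\le G$ may contain many large shallow vortices, and they cannot be removed by deleting few vertices. We show that each of them lies in a region where perfect matchings have little freedom (Theorem~\ref{structure}). The reason is a counting argument. In a bipartite region of a matching covered graph, branching must occur in both colour classes. A large wall of usable edges therefore lets us control the parity of every path. Connecting such a wall to the vortex would produce $\B_t$.

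The algorithm evaluates these regions by dynamic programming. It then substitutes each result into the rest of the graph by a gadget. An arbitrary gadget could create new vortices. We use a gadget that is itself a shallow vortex, so that it is a topological minor of the region it replaces. The remaining graph excludes some $\SV_k$, and we apply the algorithm of \cite{TW} to it as a black box.

\section{Definitions and preliminary results}

We write $N(D)$ for the set of vertices outside $D$ with a neighbour in $D$, and $N[D]=D\cup N(D)$. The function $|N(\cdot)|$ is submodular.

An edge is \emph{admissible} if it lies in a perfect matching. A connected graph with an edge is \emph{matching covered} if all its edges are admissible. Such a graph is $2$-connected unless it is $K_2$. If $G$ has a perfect matching, its \emph{elementary components} are the components of the subgraph formed by the admissible edges. They are matching covered, they can be found in polynomial time, and $\PM(G)$ is the product of their values. See \cite{LP}.

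\subsection{Walls and shallow drawings}

An \emph{$r$-wall} is a subdivision of the elementary one. Its \emph{nails} are the original vertices. Rows, columns, bricks, subwalls and the perimeter have their usual meaning. \emph{Bottom pegs} are defined like top pegs. A \emph{vortex wall of order $t$} is any subdivision of $\B_t$. Its upper rows contain smaller vortex walls, which we call its \emph{parts}. Every $\B_t$ is a minor of some $\SV_k$. Since $\B_t$ is subcubic, a graph without a vortex wall of order $t$ has no $\SV_k$-minor.

Let $W$ be an $r$-wall in $H$ and let $|X|<r$. All rows and columns that avoid $X$ lie in one component of $H-X$, which we denote by $\beta_W(X)$. Subwalls of order greater than $|X|$ define the same component. If $r$ is large compared with $|X|$, it is the component that contains most of the nails. These components define a tangle $\T_W$ whose order grows with $r$. Two walls of order at least $\theta$ are \emph{$\theta$-aligned} if they define the same component for every $X$ with $|X|<\theta$.

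The \emph{compass} of $W$ in $H$ is the subgraph induced by the perimeter and those components of its complement that meet $W$. It is $2$-connected if $H$ is. We call $W$ \emph{jump-free} in $H$ if the following holds: whenever a path has both ends in $W$, at least one of them off the perimeter, and no inner vertex in $W$, its ends lie on a common brick. In a jump-free wall, the compass of a subwall meets $W$ only in that subwall, and disjoint subwalls have disjoint compasses.

By \emph{$m$ consecutive crosses on $W$} we mean $2m$ disjoint paths, internally disjoint from $W$, that join top pegs $x_1,\dots,x_{4m}$ in the pattern of $\B_m$. The pegs are listed from left to right and need not be adjacent. Using rows and columns of $W$, the crosses can be \emph{moved} to any $4m$ top pegs of a subwall that is at least $10m$ bricks away from the perimeter.

A \emph{shallow drawing} places all vertices in a rectangle and has no crossings inside it. Edges may leave the rectangle, but only along arcs above the top side that belong to a family of consecutive crosses. Designated vertices of degree one, called \emph{terminals}, lie on the bottom side. The graph $\B_t$ has a shallow drawing.

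\begin{lemma}\label{layout}
Let $F$ be a subcubic graph with a shallow drawing that has $m$ crosses, and let $c\ge20$. Every sufficiently large wall with $m$ consecutive crosses contains a subdivision of $F$ whose terminals are at any prescribed bottom pegs, in the given order.

Moreover, each other vertex of $F$, and an inner segment of each edge, can be placed in its own $c$-subwall, called its \emph{tile}. The tiles are disjoint and far from the perimeter. The subdivision meets a tile only in that vertex with its incident paths, or in that segment. It enters the tile at the middle of at most three different sides.
\end{lemma}

\begin{proof}
Redraw $F$ with horizontal and vertical segments, reserving a small square for each vertex and each edge. Approximate the drawing in a sufficiently fine hexagonal lattice. Use the upper and lower rows of the wall to connect the drawing to the given pegs.
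\end{proof}

\subsection{Tools from graph minors}

For tangles we follow \cite{GM10,LT}. In $(A,B)\in\T$, the side $A$ is the small one. A tangle \emph{controls} a $K_p$-model if no branch set lies in the small side of a separation of order less than $p$. A set $Y$ is \emph{free} if it lies in no small side of order less than $|Y|$. The free sets of size at most the order of the tangle are the independent sets of a matroid \cite{GM10}. A \emph{fork at $v$} consists of $v$ and two of its neighbours.

\begin{proposition}[{\cite[Theorem 3.4 and Lemma 3.2]{LT}}]\label{forks}
Let $\T$ be a tangle in $H$ of order at least $(3h+1)^4+3$.
\begin{enumerate}
\item[(i)] Let $S$ be a set of vertices of degree at least two. Either there are $h$ disjoint forks at vertices of $S$ whose union is free, or there is a set $C$ with $|C|\le(3h+1)^4$ such that each $v\in S\setminus C$ lies in $A\setminus B$ for some $(A,B)\in\T-C$ of order at most two.
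\item[(ii)] Suppose $\T$ controls a $K_{5h}$-model, and there are disjoint forks at $v_1,\dots,v_h$ with free union. Then every subcubic graph on $[h]$ has a subdivision in $H$ in which $i$ is placed at $v_i$.
\end{enumerate}
\end{proposition}

An \emph{odd $K_\ell$-model} consists of $\ell$ disjoint, properly $2$-coloured trees, any two of which are joined by a monochromatic edge.

\begin{proposition}[\cite{GGRSV}]\label{odd}
For every $\ell$ and every sufficiently large $p$ the following holds. If $H$ has a $K_p$-model, then either $H$ has an odd $K_\ell$-model, or there is a set $X$ with $|X|<8\ell$ such that the block of $H-X$ that meets all branch sets disjoint from $X$ is bipartite.
\end{proposition}

The \emph{$\lambda$-apex grid} is the $(\lambda\times\lambda)$-grid with an additional vertex adjacent to all others.

\begin{proposition}[\cite{GM16,GM9,Gro}]\label{local}
For every $p$ there are $a_0,d,\lambda$ such that the following holds for every tangle $\T$ in $H$ of sufficiently large order that controls no $K_p$-model. There are disjoint sets $A_0,T\subseteq V(H)$ with $|A_0|\le a_0$ such that:
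\begin{enumerate}
\item[(i)] each component $E$ of $H-A_0-T$ has at most $d$ neighbours in $T$, and lies in the small side of the separation with separator $A_0\cup N(E)$;
\item[(ii)] the graph obtained from $H[T]$ by making each $N(E)\cap T$ a clique has no $\lambda$-apex grid minor.
\end{enumerate}
\end{proposition}

This is a coarse form of the local structure theorem \cite[(3.1)]{GM16}. The set $T$ consists of the vertices on the surface and the adhesion sets of the linear decompositions of the vortices \cite[(8.1)]{GM9}. The graph in (ii) is almost embeddable without apices. Minors of such graphs have bounded local treewidth \cite{Gro}.

Flat walls are as in \cite{KTW}. After discarding a few outer layers, a flat wall is jump-free and its subwalls are flat. Deleting vertices off the wall preserves flatness.

\begin{proposition}[Flat Wall Theorem \cite{GM13,KTW}]\label{flat}
For every $p$ there is $a'$ such that, for every $r$ and every sufficiently large wall $W$ in $H$, either $\T_W$ controls a $K_p$-model, or $W$ has an $r$-subwall that is flat in $H-A'$ for some set $A'$ with $|A'|\le a'$.
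\end{proposition}

\begin{proposition}[Rerouting \cite{GM22,GST}]\label{reroute}
For all $k,r$ the following holds for every sufficiently large flat wall $W$ in $H$. If a linkage of at most $k$ paths has no end in the compass of $W$, then some linkage with the same pairs of ends avoids the compass of the central $r$-subwall.
\end{proposition}

The cited statements concern a part of $H$ drawn in a disk. They apply to flat walls after each cell is replaced by an edge or a claw, since at most one path can traverse a cell.

\begin{proposition}[\cite{CKL}]\label{unbreak}
For every $k$ there are $q$ and a polynomial-time algorithm that computes a tree decomposition of adhesion at most $k$ with the following property. For every bag and every separation of order at most $k$, one side contains at most $q$ vertices of the bag.
\end{proposition}

\begin{proposition}[\cite{TW}]\label{kav}
For every $k$, \CPM\ is polynomial-time solvable on $\SV_k$-minor-free graphs.
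\end{proposition}

\section{Combinatorial results}

The aim of this section is the following theorem.

\begin{theorem}\label{structure}
For every $t$ there are $a,\theta,r,s_0$ with the following property. Let $\B_t\not\le H$, and let $U$ be a vortex wall in $H$ of order at least $s_0$. Then there is a set $A$ of at most $a$ vertices such that no matching covered subgraph of $H-A$ contains an $r$-wall that is $\theta$-aligned with $U$.
\end{theorem}

\subsection{Rooting a vortex wall}

The first lemma is a version of the rooted grid theorem of Marx, Seymour and Wollan \cite{MSW} that preserves the crosses.

\begin{lemma}\label{root}
For all $k,s$ the following holds for every sufficiently large vortex wall $U$ in $H$. Let $|Y|=k$, and suppose that $\beta_U(X)$ meets $Y$ whenever $|X|<k$. Then $U$ has a part $U'$ of order at least $s$, disjoint from $Y$, and there are $k$ disjoint paths from $Y$ to bottom pegs of $U'$ that meet $U'$ only in their ends.
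\end{lemma}

\begin{proof}
Let $U_0$ be a large part that avoids $Y$. We construct large parts $U_0\supseteq U_1\supseteq\dots\supseteq U_k$, together with $i$ disjoint $Y$--$U_i$ paths that end at bottom pegs of $U_i$ at least five columns apart.

Suppose this is done for some $i<k$. By hypothesis, no set of fewer than $k$ vertices separates $Y$ from $U_i$. By the augmenting form of Menger's theorem, there are $i+1$ disjoint $Y$--$U_i$ paths whose ends in $U_i$ are the old ends and one new vertex $v$. Choose a part $U_{i+1}$ in the upper third of $U_i$, horizontally far from $v$. Choose $i+1$ of its bottom pegs, five columns apart, as targets. Fix $k$ rows of $U_i$ below $U_{i+1}$.

Each of the $i+1$ ends has its own path in $U_i-U_{i+1}$ that meets all $k$ rows, and these paths can be chosen disjoint. Indeed, $v$ walks to the nearest column and follows it. Each old end follows its own column, or a neighbouring one if $v$ is in the way. The targets also have disjoint paths down through the $k$ rows. A set of at most $i$ vertices misses one path of each kind and one of the rows. By Menger's theorem, the ends are linked to the targets inside $U_i$, avoiding the rest of $U_{i+1}$. This completes the step.
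\end{proof}

\subsection{Branching in both colours}

\begin{lemma}\label{hall}
Let $L$ be matching covered, let $J$ be a $2$-connected bipartite induced subgraph of $L$, and let $R\subseteq V(J)$ with $|R|\ge3$. Call $v\in V(J)$ \emph{rich} if $v\in R$ or $J$ has three $v$--$R$ paths that share only $v$.

Let $\Theta$ be the union of two adjacent bricks of a wall in $J$, and assume that all nails on $\Theta$ are rich. Assume also that every vertex of $J$ with a neighbour outside $J$ is joined to $R$ by a path in $J-V(\Theta)$. Then $\Theta$ contains rich vertices from both colour classes of $J$.
\end{lemma}

\begin{proof}
We first show that each component of the subgraph of $J$ induced by the non-rich vertices has exactly two neighbours in $J$. By Menger's theorem, a vertex is non-rich exactly if it lies in a connected set $D\subseteq V(J)\setminus R$ with $|N_J(D)|\le2$. Let $D$ be a maximal such set. Suppose some neighbour of $D$ lies in another such set $D'$.

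If $D\cap D'\ne\emptyset$, then $|N_J(D\cap D')|\ge2$ by $2$-connectivity, and submodularity gives $|N_J(D\cup D')|\le2$. If $D\cap D'=\emptyset$, each of the two sets contains a neighbour of the other, and the same bound holds. Both cases contradict maximality. So all neighbours of $D$ are rich, and $2$-connectivity shows that there are exactly two.

Let $V_1,V_2$ be the colour classes. Suppose that $\Theta$ has $m$ rich vertices, all in $V_1$. They cut $\Theta$ into $m+1$ paths with distinct pairs of ends. The interior of each path is non-empty. It lies in a non-rich component $E$ whose neighbours in $J$ are the two ends. Thus we obtain $m+1$ distinct components.

No vertex of $E$ has a neighbour outside $J$, since its path to $R$ would give $E$ a third neighbour in $J$. Hence every edge leaving $E$ starts in $V_2$. Every perfect matching of $L$ therefore has exactly $|E\cap V_2|-|E\cap V_1|$ edges leaving $E$. This number is positive because $L$ is matching covered. So $m+1$ components must be matched into $m$ vertices, which is impossible.
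\end{proof}

\begin{lemma}\label{build}
For every $t$ the following holds for every sufficiently large wall $W$. Let $L$ be a matching covered subgraph of $H$ in which $W$ is jump-free. Suppose $H$ has $3t$ consecutive crosses on $W$ that meet the compass of $W$ in $L$ only in their ends. Then $\B_t\le H$.
\end{lemma}

\begin{proof}
All compasses are taken in $L$. Let $c$ be large in terms of $t$, and let $W$ be large in terms of $c$. We consider the $c$-subwalls that are far from the perimeter.

Suppose first that all of them have non-bipartite compasses. Lay out $\B_t$ by Lemma~\ref{layout}, with tiles of order $c$. In a $2$-connected non-bipartite graph, any two vertices are joined by paths of both parities. We can therefore reroute each edge inside the compass of its tile so that it becomes an odd path.

Now suppose that one of them, $W'$, has a bipartite compass $J'$. Move the crosses to top pegs of $W'$ that are far apart. Call a path with ends in $J'$ \emph{consistent} if it is even exactly when its ends have the same colour. We extract one cross with two consistent paths from each group of three successive crosses.

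If the group has no such cross already, then its first and third crosses each contain an inconsistent path. Let the middle cross consist of $P$ from $x_1$ to $x_3$ and $Q$ from $x_2$ to $x_4$. If $P$ is inconsistent, extend it from $x_1$ along the top row to the right end of an inconsistent path of the first cross, and continue along that path. If $Q$ is inconsistent, extend it from $x_4$ through the third cross in the same way. The result is a cross with two consistent paths.

Continue the ends of these $t$ crosses down their columns to a subwall $W''$ that avoids the first three rows of $W'$. The compass of $W''$ together with the $t$ crosses is bipartite. Lay out $\B_t$ in $W''$ with tiles of order $20$.

Consider the tile of a vertex of $\B_t$. Apply Lemma~\ref{hall} with $J$ its compass, $\Theta$ two central bricks, and $R$ three side midpoints that include those used by the layout. Vertices of $J$ with neighbours outside $J$ lie on the perimeter of the tile, which contains $R$. So the lemma applies, and each colour class contains a vertex with three paths to $R$. We may thus place every vertex of $\B_t$ on a vertex of its own colour. All edges then become odd paths.
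\end{proof}

\subsection{Proof of Theorem~\ref{structure}}

Let $h=|V(\B_t)|$ and $\ell=h+3|E(\B_t)|$. Choose $p\ge8\ell+5h$ large enough for Proposition~\ref{odd}. Take $a_0,d,\lambda$ from Proposition~\ref{local}, with $\lambda>d$, and take $a'$ from Proposition~\ref{flat}. Put
\[
k=(12t)^2,\qquad a=\max\{a_0,\ 8\ell+(12h+1)^4\},\qquad \theta=a+a'+d+k+p+3 .
\]
Choose $s_0$ large in terms of these numbers, and then $r$ large in terms of $s_0$. Replacing $U$ by a part, we may assume that its order is $s_0$. Let $\T=\T_U$.

\paragraph{Case 1: $\T$ controls a $K_p$-model.}
An odd $K_\ell$-model would give $\B_t\le H$. To see this, assign one tree to each vertex of $\B_t$, and three trees $T_1,T_2,T_3$ to each edge. Route the edge through $T_1,T_2$ or through $T_1,T_3,T_2$. The two routes have the same ends, and their numbers of monochromatic edges differ by one. So one of them is odd.

Proposition~\ref{odd} therefore gives a set $X$ and a bipartite block $K$ of $H-X$, with colour classes $V_1,V_2$. The tangle $\T-X$ controls a $K_{5h}$-model. Apply Proposition~\ref{forks}(i) in $H-X$ to $V_1$ and to $V_2$, asking for $4h$ forks.

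Suppose we obtain forks for both classes. Keep $h$ forks at $V_1$, and extend their union to a maximal free set using the vertices of the $4h$ forks at $V_2$. At least $9h$ of these $12h$ vertices are added, and they include $h$ whole forks. By Proposition~\ref{forks}(ii), $H-X$ contains a subdivision of $\B_t$ whose two colour classes are placed in $V_1$ and $V_2$. It is $2$-connected, so it lies in $K$. Hence it is a bisubdivision, a contradiction.

So we obtain a set $C$ for one class, say $V_2$. Let $A=X\cup C$. Suppose that a matching covered graph $L\subseteq H-A$ contains an $r$-wall $W$ that is $\theta$-aligned with $U$.

We claim that $L\subseteq K$. Otherwise, some set $X'$ consisting of $X$ and at most one more vertex separates $L-X'$ from $K-X'$. But $\beta_U(X')$ contains a row of $W$ and a branch set of the clique model, and that branch set meets $K$. This proves the claim.

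Apply Lemma~\ref{hall} with $J=L$, where $R$ is the set of nails of $W$ at least three bricks away from the perimeter. We obtain a rich vertex $v\in V_2$. By the choice of $C$, there is a set $X''$ consisting of $A$ and at most two more vertices such that $v\notin X''\cup\beta_U(X'')$. Since $v$ is rich, the same holds for some vertex of $R$. But two vertices cannot separate a vertex of $R$ from $\beta_W(X'')=\beta_U(X'')$. This is a contradiction.

\paragraph{Case 2: $\T$ controls no $K_p$-model.}
Take $A_0,T$ from Proposition~\ref{local}, and let $A=A_0$. Suppose again that a matching covered graph $L\subseteq H-A$ contains an $r$-wall $W$ that is $\theta$-aligned with $U$. As $\theta\ge p$, the tangle $\T_W$ controls no $K_p$-model either. So $W$ has a large subwall that is flat in $H-A'$, where $A'\supseteq A_0$ and $|A'|\le a+a'$. Unless stated otherwise, compasses are now taken in $H-A'$.

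\emph{Step 1: removing the apices.} Inside the flat wall take a large square array of large disjoint subwalls. We claim that one of their compasses has no neighbour in $A'\setminus A_0$.

Otherwise, by the bipartite Ramsey theorem, one vertex $z\in A'\setminus A_0$ has a neighbour in every compass of some $\lambda\times\lambda$ subarray. Join these compasses along rows and columns of $W$. Together with $z$, they form a model of the $\lambda$-apex grid in $H-A_0$.

Each branch set other than $\{z\}$ contains a wall that is $\theta$-aligned with $U$. So it is not contained in a component $E$ of $H-A_0-T$, and therefore it meets $T$. If $z$ lay in such a component $E$, then all $\lambda^2>d$ other branch sets would meet $N(E)\cap T$. So $z\in T$. Restricting the branch sets to $T$ now contradicts Proposition~\ref{local}(ii).

Let $W_1$ be a subwall as in the claim. Since $L$ avoids $A_0$, the wall $W_1$ is jump-free in $L$. The compasses in $L$ of its subwalls are contained in their compasses in $H-A'$.

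\emph{Step 2: separating the vortex from the wall.} Let $Q$ consist of the vertices of $U$ that represent vertices of $\B_{s_0}$ or lie in $A'$. Then $U-Q$ is a linkage, and both $|Q|$ and the number of paths are bounded in terms of $s_0$ and $|A'|$. Choose a large subwall $W_2$ of $W_1$ whose compass avoids $Q$ and the ends of this linkage.

Apply Proposition~\ref{reroute} in $H-A'-Q$. We obtain a vortex wall $U^*$ with the same nails as $U$ that avoids the compass $K_3$ of a large central subwall $W_3$ of $W_2$. We may assume that $W_3$ is at least $10k$ bricks away from the perimeter of $W_2$. Since the nails are unchanged, $U^*$ is $\theta$-aligned with $U$, and hence with $W$.

\emph{Step 3: linking them.} Let $Y$ be a set of $k$ top pegs of $W_3$, and let $H^\circ=H-(V(K_3)\setminus Y)$. We check the hypothesis of Lemma~\ref{root} for $U^*$ and $Y$ in $H^\circ$.

Let $|X|<k$, and let $\beta^\circ$ be the component $\beta_{U^*}(X)$ of $H^\circ-X$. In $W_2$ there are $k$ disjoint cycles around $W_3$, and $k$ disjoint paths from $Y$ that cross all of them. So one of the cycles, say $O$, avoids $X$ and is connected to $Y$ in $H^\circ-X$.

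The cycle $O$ lies in $\beta_W(X\cup A')=\beta_{U^*}(X\cup A')$. This component and $\beta^\circ$ each contain most nails of $U^*$, so they share a nail. Take a shortest path in $H-X-A'$ from that nail to $O$. The nail lies outside the compass of $W_2$. By jump-freeness, $O$ separates it from $K_3$ in $H-A'$. So the path lies in $H^\circ-X$, and $\beta^\circ$ meets $Y$, as required.

Lemma~\ref{root} now links $Y$ in $H^\circ$ to bottom pegs of a large part $U'$ of $U^*$. By the Erd\H{o}s--Szekeres theorem, $12t$ of these paths arrive in the same order as they start, or in the reverse order. Continue them through $U'$, without crossings, to the ends of $3t$ of its crosses. We obtain $3t$ consecutive crosses on $W_3$ that meet $K_3$ only in their ends. Lemma~\ref{build} gives $\B_t\le H$, a contradiction. \qed

\section{Algorithmic consequences}

\subsection{Signs and gadgets}

Splitting a vertex into two vertices with a new common neighbour, and distributing its edges between them, preserves $\PM$ and bipartiteness. In this way any graph can be made subcubic.

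We also use \emph{networks}. These are weighted acyclic digraphs with in- and out-degree at most two, and with dangling input and output arcs. Replace each node $v$ by an edge $v^-v^+$ of weight one, and each arc $uv$ by an edge $u^+v^-$. The result is bipartite and subcubic. Its matchings that cover all the new vertices correspond to systems of disjoint paths between the inputs and outputs that they use.

A series-parallel network with $O(\log w)$ nodes and exactly $w$ paths simulates an edge of weight $w\geq1$. Negative weights can be made positive by working modulo an integer larger than twice the sum of the absolute weights of all perfect matchings. An upper bound on that sum with polynomially many bits suffices. These replacements preserve shallow drawings. For $k\ge3$ they also preserve $\SV_k$-minor-freeness, because $\SV_k$ is $3$-connected and non-planar. Hence Proposition~\ref{kav} holds for integer weights.

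For a graph $F$ with terminal set $Y$ and for $P\subseteq Y$, put $F_P=F-(Y\setminus P)$. The next lemma uses the idea of Curticapean and Xia \cite{CX} of pulling crossings to the outer face.

\begin{lemma}\label{signs}
Let $F$ be a weighted subcubic graph with an ordered set $Y$ of terminals, and let $\mathcal P$ be a set of pairs of its edges. In polynomial time one can construct a weighted subcubic graph $F'$ with the same terminals and a shallow drawing such that, for all $P\subseteq Y$,
\[
\PM(F'_P)=\sum_M(-1)^{|\{\{e,f\}\in\mathcal P\,:\,e,f\in M\}|}\prod_{e\in M}w(e),
\]
where $M$ ranges over the perfect matchings of $F_P$. If $F$ is bipartite, so is $F'$. The underlying graph of $F'$ does not depend on the weights.
\end{lemma}

\begin{proof}
Draw $F$ in a rectangle, with the terminals on the bottom side and without self-crossings. We want two edges to cross an odd number of times inside the rectangle exactly if they form a pair in $\mathcal P$.

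For each pair $\{e,f\}$ with the wrong parity, reserve four successive points $x_1,\dots,x_4$ on the top side. Pull a thin finger of $e$ to the top, and let it pass above the rectangle from $x_1$ to $x_3$. Do the same with $f$ from $x_2$ to $x_4$. Inside the rectangle, this changes the parity of the pair $\{e,f\}$. All other new crossings, including self-crossings, come in pairs. The fingers can be drawn with polynomially many crossings in total.

Orient all edges, from one colour class to the other if $F$ is bipartite. Replace each crossing inside the rectangle by the following planar network. It has two parallel directed rails and three successive rungs. The rungs go from rail $1$ to rail $2$ with weight $1$, from $2$ to $1$ with weight $-1$, and from $1$ to $2$ with weight $1$. The last arc of rail $1$ has weight $-1$. The matrix of path weights is
\[
\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-1&1\end{pmatrix}\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}-1&0\\0&1\end{pmatrix}=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
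\]
The only pair of disjoint paths consists of the two rails, and it has weight $-1$. So the network acts as a crossing that contributes $-1$ exactly when both edges are used. Finally, put the weight of each edge of $F$ on one of its segments.
\end{proof}

\begin{lemma}\label{gadget}
Let $Y=(y_1,\dots,y_k)$, and let $\tau$ be an integer-valued function on the subsets of $Y$ that is supported on sets of one parity. There is a weighted subcubic graph $\Gamma$ with terminals $Y$ and a shallow drawing such that $\PM(\Gamma_P)=2^k\tau(P)$ for all $P\subseteq Y$. The underlying graph depends only on $k$ and the parity, and the integer weights are computable in polynomial time.
\end{lemma}

\begin{proof}
Take $k$ triangles joined in a chain by single edges. Join the $i$th triangle to $y_i$ by an edge $f_i$, using different vertices of a triangle for different outside edges. A triangle is matched in exactly one way if an odd number of its outside edges is used, and in no way otherwise. So this graph has exactly one perfect matching for each $P$ of one parity, and none for the other parity. A pendant vertex at the end of the chain switches the parity.

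Add two new vertices joined by edges $e_S$, one for each $S\subseteq Y$. Give $e_S$ the weight $\hat\tau(S)=\sum_P(-1)^{|S\cap P|}\tau(P)$. Make the graph simple and subcubic by splitting vertices. Apply Lemma~\ref{signs} to the pairs $\{e_S,f_i\}$ with $y_i\in S$. For $P$ of the right parity, the value is $\sum_S(-1)^{|S\cap P|}\hat\tau(S)=2^k\tau(P)$.
\end{proof}

\subsection{Dynamic programming: proof of Theorem~\ref{algo}}

Take $a,\theta,r,s_0$ from Theorem~\ref{structure}. Take $q$ from Proposition~\ref{unbreak} for the value $\theta$, and put $\kappa=4\theta+4a$. Fix $s\ge s_0$ large in terms of $\kappa$ and $q$. In particular, $s$ is large enough to apply Lemmas~\ref{root} and~\ref{layout} to all gadgets of Lemma~\ref{gadget} with at most $\kappa$ terminals.

\paragraph{The tables.}
Let $C$ be a connected vertex set of $G$ with $|N(C)|\le\kappa$, and let $P\subseteq N(C)$. Write $G\langle C,P\rangle$ for $G[C\cup P]$ without the edges inside $P$. There are polynomially many such pairs $(C,P)$. We process them by increasing $|C|$. If $G\langle C,P\rangle$ has a perfect matching, we compute $\PM(L)$ for \emph{each} of its elementary components $L$. The components of $G$ are among the sets $C$, so this determines $\PM(G)$. All stored numbers are values of subgraphs of $G$, so they have polynomially many bits.

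We use the following fact twice.
\begin{itemize}
\item[$(*)$] Let $J'$ be a subgraph of $J$ such that both $J'$ and $J-V(J')$ have perfect matchings. Then every admissible edge of $J'$ is admissible in $J$. So each elementary component of $J'$ lies in an elementary component of $J$.
\end{itemize}

Fix $C$ and $P$, and put $Z=N(C)$, $H=G[N[C]]$ and $J=G\langle C,P\rangle$.

\paragraph{Locating the vortices.}
Let $U$ be a vortex wall of order $s$ in $H$. Among the sets $D\subseteq C$ that contain a row of $U$, choose one with $|N(D)|$ minimum. Subject to this, choose it inclusion-minimal, and call it $D_U$. It is connected, and $|N(D_U)|\le|Z|\le\kappa$.

We claim that any two such sets $D=D_U$ and $D'=D_{U'}$ are nested, or else disjoint and non-adjacent. Take rows of $U$ and $U'$ that avoid $N(D)\cup N(D')$. They lie in $D$ and $D'$, respectively.

Suppose the row of $U$ lies in $D'$. Since $|N(D\cup D')|\ge|N(D')|$, submodularity gives $|N(D\cap D')|\le|N(D)|$. By minimality, $D\subseteq D'$. The case where the row of $U'$ lies in $D$ is symmetric. In the remaining case the rows lie in $D\setminus N[D']$ and $D'\setminus N[D]$. Counting neighbours gives
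\[
|N(D\setminus N[D'])|+|N(D'\setminus N[D])|\le|N(D)|+|N(D')| .
\]
So both differences are optimal, and minimality yields $D\cap N[D']=\emptyset$. This proves the claim.

The set $D_U$ depends only on the nails of $U$. We can list all possible placements of the vertices of $\B_s$ using the disjoint paths algorithm \cite{GM13}. For each placement we find $D_U$ by trying all separators of size at most $\kappa$. So all the sets $D_U$ can be found in polynomial time.

\paragraph{Case A: no $D_U$ equals $C$.}
Let $D_1,\dots,D_m$ be the maximal sets $D_U$; possibly $m=0$. Consider $D_i=D_U$ and $Y=N(D_i)$. If $|X|<|Y|$, then $\beta_U(X)$ meets $Y$. Otherwise it would be a subset of $D_i$ with fewer neighbours. So Lemma~\ref{root} applies. The resulting part and paths lie in $H[N[D_i]]$, and they meet $Y$ only in the first vertices of the paths.

By Lemma~\ref{layout}, there is an order of $Y$ for which every gadget of Lemma~\ref{gadget} on $Y$ has a subdivision in $H[N[D_i]]$ that fixes the terminals. We find such an order with the disjoint paths algorithm.

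Replace each $D_i$ by such a gadget, obtaining a graph $H^*$. We claim that $H^*$ has no vortex wall of order $s^*$, where $s^*$ exceeds both $s$ and the size of every gadget. Such a wall would lift to a vortex wall $\tilde U$ in $H$. Let $U$ be a part of $\tilde U$ of order $s$. Then $D_U\subseteq D_i$ for some $i$, so $D_i$ contains a whole row of $\tilde U$. The corresponding row in $H^*$ would lie in one gadget, which is too small. Thus $H^*$ excludes a fixed $\SV_k$ as a minor.

Now let $L$ be an elementary component of $J$. For $P'\subseteq N(D_i)$, we define $\tau_i(P')$ as follows. If no perfect matching of $L$ matches exactly the vertices $P'$ into $D_i$, put $\tau_i(P')=0$. Otherwise let $\tau_i(P')$ be the total weight of the matchings of $L$ that cover exactly $(D_i\cap V(L))\cup P'$ and use only edges that meet $D_i$.

This value is available from the tables. Extend a witnessing matching of $L$ to a perfect matching of $J$, and let $P''$ be the set of vertices that it matches into $D_i$. By $(*)$, $\tau_i(P')$ is the product of the stored values of those elementary components of $G\langle D_i,P''\rangle$ that lie in $L$.

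The function $\tau_i$ is supported on sets of one parity. Attach the gadgets for $\tau_1,\dots,\tau_m$ to $L-\bigcup_iD_i$, omitting the terminals that are not in $L$. This is a subgraph of a graph $H^*$ as above. Its value is $\PM(L)$ times a known power of two. We compute it by Proposition~\ref{kav}.

\paragraph{Case B: $D_U=C$ for some $U$.}
Compute the decomposition of $H$ from Proposition~\ref{unbreak}. Orient each tree edge towards the side that contains $\beta_U(X)$, where $X$ is its adhesion set. Let $T$ be the bag of a sink. Each component $E$ of $H-T$ has at most $\theta$ neighbours and contains no row of $U$. We need two further facts.

First, $|E\cap Z|\le\theta$. Indeed, $C\setminus N[E]$ contains a row of $U$, and its neighbours lie in $N(E)\cup(Z\setminus E)$. Since $D_U=C$, it has at least $|Z|$ neighbours.

Second, if $|X|<\theta$, then all but at most $q$ vertices of $T$ lie in $\beta_U(X)$. Otherwise Proposition~\ref{unbreak} gives $|T\cap\beta_U(X)|\le q$. Add these vertices to $X$, obtaining $X'$. Then $\beta_U(X')$ avoids $T$. So a component of $H-T$ contains a row of $U$, a contradiction.

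Let $A$ be the set from Theorem~\ref{structure}, and let $L_0$ be an elementary component of $J$. Enumerate the possible sets $F$ of edges of a perfect matching of $L_0$ that meet $A$. There are polynomially many. We have
\[
\PM(L_0)=\sum_F\Big(\prod_{e\in F}w(e)\Big)\,\PM(L_0-V(F)).
\]
So it suffices to evaluate each elementary component $L$ of $L_0-V(F)$. Note that $L$ avoids $A$ and is also an elementary component of $J-V(F)$.

Put $T'=T\cup Z\cup V(F)$. By the first fact, each component $D$ of $H-T'$ has at most $2\theta+2a=\kappa/2$ neighbours in $G$. It is a proper subset of $C$. Call the components of $L-T'$ \emph{pieces}. Let $\hat L$ be obtained from $L$ by contracting each piece to a vertex.

The treewidth of $\hat L$ is bounded in terms of $t$. Otherwise the Grid Theorem \cite{GM5} gives a very large wall in $\hat L$, which lifts to a wall $W$ in $L$. Since pieces are pairwise non-adjacent, each row of $W$ contains more than $q+\kappa+2a$ vertices of $T'$, and hence more than $q$ vertices of $T$. By the second fact, $W$ is $\theta$-aligned with $U$. An $r$-subwall of $W$ now contradicts Theorem~\ref{structure}. In particular, we can find a suitable set $A$ by trying all sets of size at most $a$ and testing this treewidth bound.

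It remains to compute a table for each piece $E'$. Let $D$ be the component of $H-T'$ that contains $E'$. Enumerate the sets $F'$ of edges leaving $E'$ that occur as the restriction of a perfect matching of $L$. They have size at most $\kappa/2$. Extend a witnessing matching to a perfect matching of $J-V(F)$, and let $Q$ be the set of vertices of $D$ that it matches out of $D$. Then $|Q|\le\kappa/2$.

By $(*)$, each elementary component of $G[D\setminus Q]$ lies in $E'$ or avoids it. So $\PM(L[E']-V(F'))$ is the product of the values of those that lie in $E'$. These values are stored, because each component $C'$ of $G[D\setminus Q]$ satisfies $|N(C')|\le\kappa$ and $|C'|<|C|$.

Multiply by the weight of $F'$, and sum over the sets $F'$ with the same ends in $T'$. This gives, for each subset of the neighbours of $E'$, the weight of matching exactly that subset into $E'$. Standard dynamic programming on a tree decomposition of $\hat L$ now computes $\PM(L)$. \qed

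\subsection{The complexity lower bound}

\begin{lemma}\label{universal}
If $F$ is bipartite and subcubic and has a shallow drawing, then $F\le\B_t$ for some $t$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{layout} in a large $\B_t$. Inside its tile, place each vertex of $F$ on a central nail of its own colour. Since $\B_t$ is bipartite, all edges become odd paths.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $\B_t\notin\mathcal G$, then no member of $\mathcal G$ contains a bisubdivision of $\B_t$, and Theorem~\ref{algo} applies.

Otherwise, by Lemma~\ref{universal}, $\mathcal G$ contains every bipartite subcubic graph that has a shallow drawing. Given any bipartite graph, make it subcubic by splitting vertices. Apply Lemma~\ref{signs} with $Y=\emptyset$ and $\mathcal P=\emptyset$. Then remove the weights $-1$ using networks and a large modulus. The result is an unweighted graph in $\mathcal G$ whose number of perfect matchings determines that of the given graph. Hardness follows from \cite{Val}.
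\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The class is closed. It misses some $\B_t$ exactly if $F\le\B_t$ for some $F\in\mathcal F$ and some $t$. Such an $F$ is bipartite, subcubic and in $\mathcal S$.

Conversely, each $\SV_k$ is a minor of a subcubic graph with a shallow drawing, and hence of some $\B_t$. So a subcubic graph in $\mathcal S$ has a subdivision in some $\B_t$, from which it inherits a shallow drawing. If it is also bipartite, Lemma~\ref{universal} applies.
\end{proof}

\section{Conclusion}

The shallow vortex remains the only obstruction to counting perfect matchings when minor-closure is dropped, provided that it is taken with the right parities. The only other tractable regions that appear are those of Theorem~\ref{structure}, where few edges control all perfect matchings.

We leave two questions open. The first is to obtain explicit bounds on the degree of the polynomial in Theorem~\ref{algo}. The second is whether the theorem extends to graphs that exclude only a \emph{conformal} bisubdivision of $\B_t$ or of finitely many variants of it. Our proof uses freely that the vertices outside the bisubdivision need not be matched. An extension would have to cover all Pfaffian graphs, and so it would require a structural understanding of them in the non-bipartite case.

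\end{document}
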